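\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{kathm}{Kragh--Abouzaid theorem}
\newtheorem*{shyp}{Standing hypotheses}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{defis}{Definitions}
\newtheorem*{notas}{Notations}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cl{\mathcal{L}}
\def\cy{\mathcal{Y}}
\def\ck{\mathcal{K}}
\def\cn{\mathcal{N}}
\def\cb{\mathcal{B}}
\def\tM{\widetilde M}

\title{A multidimensional Birkhoff theorem\\ without exactness or recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a time-periodic Tonelli Hamiltonian on the cotangent bundle of a closed connected
manifold $M$, and let $\cl$ be a closed connected $C^1$ Lagrangian submanifold invariant under its
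time-one map. We prove that $\cl$ projects onto $M$ as a covering if and only if the Maslov class of
its suspension vanishes. Nothing is assumed about the Liouville class of $\cl$, its topology, or the
dynamics on it. When $M$ is a torus or is simply connected, this characterizes the invariant graphs.
We also show that an invariant Lagrangian submanifold homologous to the zero section need not be a
graph.
\end{abstract}

\section{Introduction and Main Results}

Birkhoff \cite{Bi} proved that an essential invariant curve of an area preserving twist map is a
graph. In higher dimensions the curve is replaced by a Lagrangian submanifold $\cl$ of $T^*M$, and the
twist condition by the convexity of a Hamiltonian in the fibers.

The known extensions are of two kinds. In those of Herman and of Bialy and Polterovich, the dynamics on
$\cl$ is assumed to be chain recurrent. Convexity forces the tangent space of $\cl$ to turn in a fixed
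direction with respect to the vertical, and when the Maslov class is zero, recurrence prevents it from
turning at all. In those that began with Arnaud's theorem \cite{Ar}, the dynamics is arbitrary, but
$\cl$ is exact up to a translation by a closed $1$-form. Exactness provides a graph selector, to which
weak KAM theory is applied.

\medskip
\noindent{\bf Question:} is there a Birkhoff theorem that needs neither recurrence nor exactness?
\medskip

We answer this with a necessary and sufficient condition. Let $M$ be a closed connected manifold,
$\pi:T^*M\to M$ the projection, and $\T=\R/\Z$.

\begin{defi}
A $C^2$ function $H:T^*M\times\T\to\R$ is a \emph{Tonelli Hamiltonian} if $\partial_p^2H$ is positive
definite, $H$ is superlinear in $p$, and its Hamiltonian flow $(\varphi^{s,t})$ is complete.
\end{defi}

\begin{defis}
Let $\cl$ be a $C^1$ Lagrangian submanifold with $\varphi^{0,1}(\cl)=\cl$, and put
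$\cl_t=\varphi^{0,t}(\cl)$.
\begin{itemize}
\item The \emph{suspension} of $\cl$ is $\cy=\{(x,t)\in T^*M\times\T;\ x\in\cl_t\}$. It carries the
flow $\Phi^s(x,t)=(\varphi^{t,t+s}(x),t+s)$.
\item Let $V_x=\ker D\pi(x)$ and $\kappa(x,t)=\dim(T_x\cl_t\cap V_x)$. A point of $\cy$ is
\emph{singular} if $\kappa>0$ there.
\item Fix a compatible complex structure and write $T_x\cl_t=U(V_x)$ with $U$ unitary. The
\emph{Maslov class} $\mu_\cy\in H^1(\cy;\Z)$ is the class of the map $(\det U)^2:\cy\to S^1$. Its
restriction to $t=0$ is the usual Maslov class $\mu_\cl$ of $\cl$.
\end{itemize}
\end{defis}

\begin{mainthm}
Let $H:T^*M\times\T\to\R$ be a Tonelli Hamiltonian and let $\cl\subset T^*M$ be a closed connected
$C^1$ Lagrangian submanifold invariant under $\varphi^{0,1}$. The following are equivalent.
\begin{itemize}
\item[(i)] $\pi_{|\cl}:\cl\to M$ is a $C^1$ covering, that is, a local diffeomorphism.
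\item[(ii)] $\mu_\cy=0$.
\item[(iii)] $\mu_\cl=0$, and some orbit of $\cy$ is singular at only finitely many positive times.
\end{itemize}
When they hold, $\cy$ has no singular point.
\end{mainthm}

Here is how this compares with earlier work.
\begin{itemize}
\item Herman \cite{He} proved the graph property for compact Lagrangian submanifolds of $T^*\T^n$ with
zero Maslov class, invariant under a twist map close to an integrable one, with chain recurrent
dynamics. Bialy and Polterovich \cite{BP1,BP2} obtained non-perturbative results for convex
Hamiltonians, again under chain recurrence, and asked whether this hypothesis is needed (see the
introduction of \cite{Ar}).
\item Arnaud \cite{Ar} for autonomous flows, and Arnaud and Venturelli \cite{AV} for time-one maps,
removed it when $\cl$ is Hamiltonianly isotopic to a Lagrangian graph.
\item In the autonomous case, Bernard and Oliveira dos Santos \cite{BS} treated Lipschitz
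submanifolds, and Amorim, Oh and Oliveira dos Santos \cite{AOS} replaced the Hamiltonian isotopy by
exactness.
\item Charfi \cite{Ch} weakened invariance to a recurrence property of the submanifold itself. Charfi
and Trifa \cite{CT} extended this to all closed exact Lagrangian submanifolds and to certain of their
$C^0$ limits.
\end{itemize}
All the results in the last three items rest on a graph selector. None is available under our
hypotheses, and our proof uses no Floer theory and no global generating function for $\cl$. On the
other hand, we do not treat the submanifolds of low regularity or the non-invariant ones of
\cite{BS,AOS,Ch,CT}, nor twist maps that are not Tonelli time-one maps.

\begin{cor}\label{corauto}
A closed connected $C^1$ Lagrangian submanifold invariant under an autonomous Tonelli flow is a $C^1$
covering of $M$ if and only if its Maslov class vanishes.
\end{cor}

\begin{cor}\label{cortorus}
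Assume that $\pi_1(M)$ is finite or nilpotent, for instance that $M=\T^n$. In the setting of the Main
Theorem, $\cl$ is the graph of a $C^1$ closed $1$-form if and only if $\mu_\cy=0$.
\end{cor}

The next corollary gives a positive answer to the two questions in the introduction of \cite{AV}. It
can also be deduced from \cite{CT}. We include it to show that the Main Theorem contains the exact
$C^1$ case.

\begin{cor}\label{corexact}
In the setting of the Main Theorem, assume that the Liouville class of $\cl$ belongs to
$\pi^*H^1(M;\R)$. This is the case if $\cl$ is isotopic or homotopic to the zero section. Then $\cl$ is
the graph of a $C^1$ closed $1$-form.
\end{cor}

Three natural strengthenings of the Main Theorem are false.

\begin{proposition}\label{examples}
\begin{enumerate}
\item The covering in (i) can have more than one sheet.
\item The condition $\mu_\cl=0$ alone does not imply (i).
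\item There are a smooth time-periodic Tonelli Hamiltonian on $T^*S^3$ and a closed connected oriented
Lagrangian submanifold, invariant under its time-one map and homologous to the zero section over $\Z$,
that is not a graph. There is also such an example for an autonomous Tonelli flow on $T^*(S^3\times\T)$.
\end{enumerate}
\end{proposition}

\subsection{Notations}
\begin{itemize}
\item $M$ carries a Riemannian metric, $d$ is the distance on $M$ or on its universal cover $\tM$, and
$T^*M$ carries the Sasaki metric.
\item $\lambda=p\,dq$ and $\omega=-d\lambda$. The \emph{Liouville class} of $\cl$ is
$[\lambda_{|\cl}]$, and $\cl$ is \emph{exact} if this class is zero.
\item $L(q,v,t)=\max_p\,(p\cdot v-H(q,p,t))$ is the Lagrangian function.
\item $P$ is a number such that $|p|\le P-1$ on $\cy$.
\item $\cy^e=\{(x,t,-H(x,t));\ (x,t)\in\cy\}$. This is a closed $C^1$ Lagrangian submanifold of
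$T^*(M\times\T)=T^*M\times\T\times\R$.
\end{itemize}

\subsection{From coverings to graphs}

\begin{lemma}\label{graph}
If $\pi_{|\cl}$ is a $C^1$ covering and the Liouville class of $\cl$ belongs to $\pi^*H^1(M;\R)$, then
$\cl$ is the graph of a $C^1$ closed $1$-form.
\end{lemma}

\begin{proof}
After a translation by a smooth closed $1$-form, $\lambda_{|\cl}=df$. The pairs $(x,x')$ of distinct
points of $\cl$ with $\pi(x)=\pi(x')$ form a compact covering space of $M$. If it is not empty,
$f(x)-f(x')$ has a critical point on it. At this point the covectors $x$ and $x'$ are equal, which is
absurd.
\end{proof}

\subsection{Structure of the article}
The main point is that (ii) rules out singular points.
\begin{itemize}
\item In Section \ref{sec2} we define an integer index on $\cy$ that increases along the orbits, and we
discretize the action.
\item In Section \ref{sec3} we study the action on the broken orbits that start where the index is
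minimal. We prove that the longer an orbit has been out of this region, the more its action can be
lowered by a monotone deformation.
\item In Section \ref{sec4} a mountain pass argument shows that an orbit whose index is always minimal
minimizes this action. Since $\cl$ is connected, the two facts are incompatible if there is a singular
point.
\end{itemize}
The tools are classical: the monotonicity of the Maslov index \cite{Du,He,BP1}, broken extremals
\cite{Cha,Go}, and the quantitative deformation lemma \cite{Wi}. The ``drop'' of Section \ref{sec3}
plays a role similar to that of the defect of calibration in \cite{AV}.

\section{An index function and a discrete action}\label{sec2}

In this section $H$ and $\cl$ are as in the Main Theorem.

\subsection{The index}
Let $\widehat\cy=\{(x,t)\in T^*M\times\R;\ x\in\cl_t\}$, which is homeomorphic to $\cl\times\R$. Along
an orbit, the crossing form of the plane $T\cl_t$ with the vertical is, up to a universal sign, the
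restriction of $\partial^2_pH$ to $T\cl_t\cap V$ (see \cite{Du}). It is definite, so the singular times
of an orbit are isolated.

\begin{lemma}\label{index}
Assume that $\mu_\cl=0$. There are a function $\nu:\widehat\cy\to\Z$, bounded on compact sets, and an
integer $m_0$ such that:
\begin{itemize}
\item $\nu$ is lower semicontinuous and $\nu+\kappa$ is upper semicontinuous;
\item $\nu(x,t+1)=\nu(x,t)+m_0$, and $\mu_\cy=0$ if and only if $m_0=0$;
\item for all $z\in\widehat\cy$ and $s>0$,
\begin{equation}\label{jump}
\nu(\Phi^sz)=\nu(z)+\sum_{0\le u<s}\kappa(\Phi^uz).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
With $U$ as in the definition of $\mu_\cy$, let $W=U\overline U^{-1}$, where the bar is conjugation
with respect to $V$. The unitary map $W$ depends only on the point of $\cy$, its determinant is
$(\det U)^2$, and $1$ is an eigenvalue of $W$ with multiplicity $\kappa$. Since the crossing forms are
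definite and all have the same sign, along the orbits the eigenvalues go through $1$ with non-zero
speed and always in the same direction. Replacing $W$ by $W^{-1}$ if necessary, this direction is
counterclockwise.

As $\mu_\cl=0$, the function $\det W$ has a continuous argument $\Theta$ on $\widehat\cy$. It satisfies
$\Theta(x,t+1)=\Theta(x,t)+2\pi m_0$ for an integer $m_0$, which vanishes exactly when $\mu_\cy=0$. Let
$\theta_i\in(0,2\pi]$ be the arguments of the eigenvalues of $W$, and set
$\nu=\frac1{2\pi}(\Theta-\sum\theta_i)$. The function $\nu+\kappa$ is given by the same formula with
$\theta_i\in[0,2\pi)$. All the assertions follow.
\end{proof}

\subsection{The discrete action}

\begin{lemma}\label{gen}
For every large integer $m$, with $\tau=1/m$, there are a number $\rho>0$ smaller than the injectivity
radius and $C^2$ functions $h_j$ on $\{(x,x')\in M^2;\ d(x,x')<\rho\}$, $m$-periodic in $j\in\Z$, with
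the following properties.
\begin{enumerate}
\item $h_j(x,x')\to+\infty$ as $d(x,x')\to\rho$.
\item If $|p|\le P$, the equation $p=-\partial_1h_j(x,x')$ has exactly one solution $x'$. It satisfies
$d(x,x')<\rho/4$ and $\varphi^{j\tau,(j+1)\tau}(x,p)=(x',\partial_2h_j(x,x'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By convexity and superlinearity there is $v_0$ such that $\partial_vL\cdot v>(P+1)|v|$ whenever
$|v|\ge v_0/4$. In particular $|\partial_pH|<v_0/4$ when $|p|\le P$. As $\tau\to0$, the map
\begin{equation}\label{short}
p\mapsto \tau^{-1}\exp_x^{-1}\big(\pi\circ\varphi^{t,t+\tau}(x,p)\big)
\end{equation}
converges to the diffeomorphism $\partial_pH(x,\cdot,t)$, in the $C^1$ topology on compact sets and
uniformly in $(x,t)$. For small $\tau$ it therefore maps $\{|\partial_pH|\le2v_0\}$ diffeomorphically
onto a set that contains the ball of radius $v_0$.

Put $\rho=v_0\tau$. For $d(x,x')<\rho$, let $h^0_j(x,x')$ be the action of the orbit from $x$ to $x'$,
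over the interval $[j\tau,(j+1)\tau]$, that we have just obtained. We have $dh_j^0=p'dx'-p\,dx$, where
$p$ and $p'$ are the initial and final momenta, so $h^0_j$ is $C^2$.

Set $h_j=h_j^0+\theta(d(x,x'))$, where $\theta$ is smooth and non-decreasing, vanishes on $[0,\rho/2]$,
and tends to $+\infty$ at $\rho$. If $x'=\exp_x(\tau v)$, then $-\partial_1h_j^0$ is uniformly close to
$\partial_vL(x,v,j\tau)$. Hence, for $d(x,x')\ge\rho/4$ and $\tau$ small,
\[
-\partial_1h_j\cdot v/|v|=-\partial_1h^0_j\cdot v/|v|+\theta'(d(x,x'))>P .
\]
So every solution of the equation in 2 satisfies $d(x,x')<\rho/4$, and there $h_j=h_j^0$. This gives 2.
\end{proof}

We fix a large $m$ and lift the $h_j$ to $\tM$.

\begin{notas}
Let $\Lambda$ be the universal cover of $\cl$. Lift the inclusion of $\cl$ to a map
$z_0:\Lambda\to T^*\tM$, and let $z_j=(q_j,p_j)$ be its composition with the lift of
$\varphi^{0,j\tau}$. We write $[y]_j$ for the point of $\cy$, at time $j\tau$, that lies below $z_j(y)$.
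Thus $[y]_{j+1}=\Phi^\tau[y]_j$. The \emph{singular times} of $y$ are those of this orbit.

Choose a primitive $f_0$ of $z_0^*\lambda$, and define $f_j$ for all $j\in\Z$ by
$f_{j+1}=f_j+h_j(q_j,q_{j+1})$. Then $df_j=z_j^*\lambda$.
\end{notas}

Locally, and up to additive constants in the $f_j$, these objects are lifts of objects that live on
compact manifolds and are $m$-periodic in $j$. The constants that we obtain by compactness will
therefore be independent of $j$ and of the choice of lifts. We use this without further comment.

\begin{lemma}\label{hess}
Assume that $j\tau$ is not a singular time of $y\in\Lambda$, and let $\sigma$ be the local inverse of
$q_j$ near $y$. For $l>j$, let $Q_{j,l}$ be the Hessian of
\[
(x_j,\dots,x_{l-1})\mapsto f_j(\sigma(x_j))+\sum_{i=j}^{l-1}h_i(x_i,x_{i+1}),\qquad x_l=q_l(y),
\]
at the critical point $x_i=q_i(y)$.
\begin{itemize}
\item[(a)] If $y$ has no singular time in $(j\tau,(j+1)\tau]$, then $Q_{j,j+1}$ is positive definite.
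\item[(b)] If $y$ has a singular time in $(j\tau,l\tau)$, then $Q_{j,l}$ takes a negative value.
\end{itemize}
\end{lemma}

\begin{proof}
We work in a chart. Let $t\in(j\tau,(j+1)\tau]$. By the convergence of \eqref{short}, the tangent
vectors at time $j\tau$ that become vertical at time $t$ form a graph $\delta p=B(t)\delta q$. The
matrix $B(t)$ is symmetric, tends to $-\infty$ as $t\downarrow j\tau$, and equals $-\partial_{11}h_j$
at $t=(j+1)\tau$.

Let $\zeta_t(s)=(\delta q(s),\delta p(s))$ solve the linearized equation with $\delta q(j\tau)=\xi\ne0$
and $\delta q(t)=0$. The quantity $\omega(\zeta_t,\partial_t\zeta_t)$ does not depend on $s$. Evaluating
it at $s=j\tau$ and at $s=t$ gives $B'(t)(\xi,\xi)=\partial_p^2H(\delta p(t),\delta p(t))>0$.

So the form $D^2(f_j\circ\sigma)-B(t)$ decreases strictly from $+\infty$ to $Q_{j,j+1}$, and it is
degenerate exactly at the singular times. This proves (a). It also shows that $Q_{j,j+1}$ takes a
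negative value if the first singular time is in $(j\tau,(j+1)\tau)$, and is degenerate if this time is
$(j+1)\tau$.

For (b), let the first singular time after $j\tau$ lie in $(k\tau,(k+1)\tau]$. Eliminating
$x_j,\dots,x_{k-1}$ in turn shows that the restriction of $Q_{j,l}$ to the variables $x_j,\dots,x_k$ is
congruent to the direct sum of the $Q_{i,i+1}$, $j\le i\le k$. If the singular time is not $(k+1)\tau$,
we are done. Otherwise $k+1<l$, and this restriction has a null vector whose $x_k$ component is not
zero. As $\partial_{12}h_k$ is invertible, this vector is not in the kernel of $Q_{j,l}$. Hence
$Q_{j,l}$ is indefinite.
\end{proof}

\section{Deformations of chains}\label{sec3}

\begin{shyp}
Until the end of Section \ref{nosing} we assume that $\mu_\cy=0$ and, aiming at a contradiction, that
$\cy$ has a singular point.
\end{shyp}

\subsection{The region of minimal index}
The function $\nu$ is now defined on $\cy$. We normalize it by $\min\nu=0$ and set
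\[
\ck=\{\nu=0\},\qquad \cn=\{\nu+\kappa=0\}.
\]
The set $\ck$ is compact and not empty. The set $\cn$ is open, contains no singular point, and so is
different from $\cy$. By \eqref{jump},
\begin{equation}\label{trap}
\Phi^{-s}(\ck)\subset\cn\subset\ck\qquad\text{for all }s>0.
\end{equation}
Thus $\ck$ is backward invariant and $\cy\setminus\cn$ is forward invariant. Being compact, each of
them contains a full orbit.

\begin{notas}
We set $K_j=\{y\in\Lambda;\ [y]_j\in\ck\}$ and $N_j=\{y\in\Lambda;\ [y]_j\in\cn\}$. Then $K_j$ is closed,
$N_j$ is open, and $K_{j+1}\subset N_j\subset K_j$. We also set
\[
R=\bigcap_{j\in\Z}K_j\neq\emptyset,\qquad \Omega=\bigcup_{j\in\Z}N_j\ne\Lambda .
\]
By \eqref{trap} and compactness, there is $r>0$ such that for every $y\in K_{j+1}$, the map $q_j$ has a
$C^1$ inverse $\sigma_{j,y}:B(q_j(y),r)\to N_j$ sending $q_j(y)$ to $y$. We take $r$ so small that the
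images of these maps project into a fixed compact subset of $\cn$.
\end{notas}

The two compact sets
\[
\ck'=\Phi^{2\tau}(\ck)\qquad\text{and}\qquad\cb=\cy\setminus\Phi^{3\tau}(\cn)
\]
are disjoint. Note that $[y]_j\in\ck'$ means $y\in K_{j-2}$, and $[y]_j\in\cb$ means $y\notin N_{j-3}$.
Because $\cl$ is embedded, there is $d_0\in(0,1)$ such that at each time $j\tau$ the slices of $\ck'$
and $\cb$ are at distance more than $3d_0$ in $T^*M$. We say that a covector on $\tM$ is \emph{near}
$\ck'$ (or $\cb$) at time $j$ if its projection is within $d_0$ of the corresponding slice.

\begin{defis}
\begin{itemize}
\item A \emph{chain} ending at time $b$ is a pair $\gamma=(y,(x_j)_{j\le b})$, where $y\in\Omega$,
$x_j\in\tM$, $d(x_j,x_{j+1})<\rho$, and $x_j=q_j(y)$ for all sufficiently negative $j$. The point $y$ is
the \emph{foot} of $\gamma$. For $y\in\Omega$, the chain $(y,(q_j(y))_{j\le b})$ is denoted by $e_b(y)$.
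\item $X_{a,b}$ is the set of chains with $y\in N_a$ and $x_j=q_j(y)$ for $j\le a$. It is a manifold
with local coordinates $x_a,\dots,x_b$, and it embeds continuously in $X_{a-1,b}$. We denote by
$X_{a,b}(x)$ the subset where $x_b=x$, and by $X_b(x)$ the union of the $X_{a,b}(x)$. A \emph{path} in
$X_b(x)$ is a continuous map from $[0,1]$ to one of the $X_{a,b}(x)$.
\item The \emph{action} of $\gamma\in X_{a,b}$ is
$S(\gamma)=f_a(y)+\sum_{j=a}^{b-1}h_j(x_j,x_{j+1})$. It does not depend on $a$, it is $C^2$ in the above
coordinates, and $S(e_b(y))=f_b(y)$.
\item The incoming and outgoing momenta at $x_j$ are $p_j^-=\partial_2h_{j-1}(x_{j-1},x_j)$ and
$p_j^+=-\partial_1h_j(x_j,x_{j+1})$. For $a\le j<b$ we have $\partial S/\partial x_j=p_j^--p_j^+$.
\item The step $(x_j,x_{j+1})$ is \emph{late} if $(x_j,p_j^+)$ is near $\cb$ at time $j$. By Lemma
\ref{gen}, its length is then less than $\rho/4$.
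\item A \emph{descendant} of $\gamma\in X_b(x)$ is the end of a path in $X_b(x)$ that starts at $\gamma$
and along which $S$ does not increase. The \emph{drop} of $\gamma$ is
\[
\Delta(\gamma)=S(\gamma)-\inf\{S(\beta);\ \beta\text{ is a descendant of }\gamma\}\in[0,+\infty].
\]
\end{itemize}
\end{defis}

The aim of this section is to bound the drop from below by the number of late steps.

\subsection{Straightening a chain}
A chain on which $dS$ is small may drift away from $\cy$ during a long stay in the region of minimal
index. We will remove this drift by replacing the beginning of the chain with a true orbit.

\begin{lemma}\label{step}
There are $\eta_0,a_0>0$ with the following property. Let $y\in N_{j+2}$, let $x'\in\tM$ satisfy
$\delta:=d(x',q_{j+1}(y))<2\eta_0$, and put $y'=\sigma_{j+1,y}(x')$. Then:
\begin{enumerate}
\item if $y\in K_{j+3}$, then $y'\in N_{j+2}$; if $y'\in K_{j+5}$, then $y\in N_{j+4}$;
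\item the step $(q_j(y),x')$ is not late;
\item $\sigma_{j,y}(q_j(y'))=y'$; the function $G(x)=f_j(\sigma_{j,y}(x))+h_j(x,x')$ does not increase
along the geodesic from $q_j(y)$ to $q_j(y')$; and $G(q_j(y))-G(q_j(y'))\ge a_0\delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $\delta$ is small, $[y']_j$ is uniformly close to $[y]_j$. So 1 follows from \eqref{trap}, and 2
from $[y]_j\in\ck'$. By Lemma \ref{hess}(a) and compactness, $G$ is uniformly strictly convex near
$q_j(y)$. The point $q_j(y')$ is critical for $G$. Finally $q_{j+1}\circ\sigma_{j,y}$ is uniformly
Lipschitz, so $\delta$ is at most a constant times $d(q_j(y),q_j(y'))$. This gives 3.
\end{proof}

Let $\gamma=(y,(x_j)_{j\le b})$ be a chain. We define points $y_j\in\Lambda$ with $q_j(y_j)=x_j$,
starting from $y_j=y$ for very negative $j$. Put $\delta_j=d(x_{j+1},q_{j+1}(y_j))$. As long as
\begin{equation}\label{open}
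j<b,\qquad y_j\in N_{j+2},\qquad \delta_j<2\eta_0,
\end{equation}
we set $y_{j+1}=\sigma_{j+1,y_j}(x_{j+1})$. Let $J^+(\gamma)$ be the first $j$ for which \eqref{open}
fails. Let $J^-(\gamma)\le J^+(\gamma)$ be the first $j$ for which the stronger condition
\begin{equation}\label{closed}
j<b,\qquad y_j\in K_{j+3},\qquad \delta_j\le\eta_0
\end{equation}
fails. On each $X_{a,b}$, the $y_j$ are continuous where they are defined. Since \eqref{open} is open
and \eqref{closed} is closed, $J^+$ is lower semicontinuous and $J^-$ is upper semicontinuous.

For real $t\le J^+(\gamma)$ we define a chain $\gamma^t$. For an integer $j$, the chain $\gamma^j$ is
$e_j(y_j)$ followed by $x_{j+1},\dots,x_b$. For $t\in[j,j+1]$, the chain $\gamma^t$ is
$e_j(\sigma_{j,y_j}(x))$ followed by $x_{j+1},\dots,x_b$, where $x$ moves at constant speed along the
geodesic from $x_j$ to $q_j(y_{j+1})$. Then $\gamma^t$ depends continuously on $(\gamma,t)$, and
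$\gamma^t=\gamma$ for very negative $t$. By Lemma \ref{step}:
\begin{itemize}
\item[(S1)] $S(\gamma^t)$ is non-increasing in $t$, and $S(\gamma^j)-S(\gamma^{j+1})\ge a_0\delta_j^2$;
\item[(S2)] every late step of $\gamma$ has index $j\ge J^+(\gamma)$, and so is also a step of
$\gamma^t$.
\end{itemize}

\begin{lemma}\label{well}
Let $w\in R$, and let $\Gamma$ be a path in $X_b(q_b(w))$ that starts at $e_b(w)$ and on which
$S<f_b(w)+a_0\eta_0^2$. Then $S\ge f_b(w)$ on $\Gamma$.
\end{lemma}

\begin{proof}
Let $I$ be the set of $s$ such that $\gamma=\Gamma(s)$ satisfies $J^-(\gamma)=b$ and $y_b=w$. It is
closed and contains $0$. For $s\in I$ we have $\gamma^b=e_b(w)$, so (S1) gives
$S(\gamma)\ge f_b(w)+a_0\sum\delta_j^2$. Hence $\delta_j<\eta_0$ for all $j$. By Lemma \ref{step}.1 and
descending induction from $y_b=w$, we also have $y_j\in N_{j+4}$ for all $j$. These conditions are open
and imply \eqref{closed}. Moreover $y_b$ is locally constant, because $q_b(y_b)$ is constant and $q_b$
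is a local diffeomorphism on $N_b$. Thus $I$ is open, and $I=[0,1]$.
\end{proof}

\subsection{A deformation lemma}

\begin{lemma}\label{deform}
For every integer $T\ge1$ and every $\varepsilon\in(0,\eta_0)$, there is $c>0$ with the following
property. For every path $\Gamma$ in some $X_b(x)$, there is a path $\Gamma_1$ in $X_b(x)$ such that,
for each $s$, the chain $\gamma=\Gamma_1(s)$ is a descendant of $\Gamma(s)$ and satisfies the following
alternative, where $J=J^-(\gamma)$ and $y=y_J$. Either
\[
S(\gamma^J)\le S(\Gamma(s))-c,
\]
or both of the following hold:
\begin{itemize}
\item[(a)] for $J-1\le j\le\min(b,J+T)$, the points of index $j$ of $\Gamma(s)$ and of $\gamma$ are
within $\varepsilon$ of $q_j(y)$;
\item[(b)] $y\in K_{J+1}$, and either $J=b$ or $y\notin K_{J+3}$.
\end{itemize}
\end{lemma}

\begin{proof}
{\sl Choice of the constants.} By Lemma \ref{gen}.2 and uniform continuity, there is $\eta>0$ with this
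property:
\begin{itemize}
\item[$(*)$] if $y\in\Lambda$, and a chain satisfies $d(x_j,q_j(y))\le\eta$ for $j=J-1,J$ and
$|p^-_j-p^+_j|\le\eta$ for $J\le j<b$, then $d(x_j,q_j(y))\le\varepsilon/2$ for
$J-1\le j\le\min(b,J+T)$.
\end{itemize}
Indeed, $(x_J,p_J^-)$ is close to $z_J(y)$, hence so is $(x_J,p_J^+)$. The flow sends the latter to
$(x_{J+1},p^-_{J+1})$, and we repeat this at most $T$ times.

Choose $\eta'>0$ such that $\delta_j\le\eta'$ implies $d(x_j,q_j(y_{j+1}))\le\eta/2$. Choose
$0<\delta\le\min(\varepsilon,\eta,r)/2$ so small that the following holds: if a chain of $X_{a+1,b}$ has
its foot in $K_{a+4}$, and we move its coordinates in $X_{a,b}$ by at most $\delta$, then the new chain
has its foot in $K_{a+3}$ and satisfies $\delta_a\le\eta_0$. The new chain then has $J^-\ge a+1$.
Finally, put $c=\min(\eta\delta,a_0\eta'^2)$.

\smallskip
{\sl The deformation.} Choose $a$ so negative that $\Gamma$ lies in $X_{a+1,b}(x)$ and all its feet lie
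in $K_{a+4}$. Give $X_{a,b}(x)$ the product metric in the coordinates $x_a,\dots,x_{b-1}$. Consider the
vector field $-\chi(|\nabla S|)\nabla S/|\nabla S|$, where $\chi$ is a smooth function with values in
$[0,1]$ that vanishes near $0$ and equals $1$ on $[\eta,+\infty)$.

The trajectory of $\Gamma(s)$ is defined up to time $\delta$. Indeed, each coordinate moves by at most
$\delta<r$, and since $S$ does not increase, Lemma \ref{gen}.1 keeps the lengths of the steps away from
$\rho$. Let $\gamma=\Gamma_1(s)$ be the point reached at time $\delta$. Then $J\ge a+1$.

\smallskip
{\sl The alternative.} Assume that $S(\gamma^J)>S(\Gamma(s))-c$. As $c\le\eta\delta$, the trajectory
contains a chain $\gamma_*$ at which $|\nabla S|<\eta$. As $c\le a_0\eta'^2$, (S1) gives
$\delta_{J-1}\le\eta'$. So the points of $\gamma$ of index $J-1$ and $J$ are within $\eta/2$ of
$q_{J-1}(y)$ and $q_J(y)$, and those of $\gamma_*$ are within $\eta$. Applying $(*)$ to $\gamma_*$
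gives (a).

Since $y_{J-1}\in K_{J+2}$, Lemma \ref{step}.1 gives $y\in K_{J+1}$. If $J<b$, then (a) gives
$\delta_J\le\varepsilon<\eta_0$. But \eqref{closed} fails at $J$, so $y\notin K_{J+3}$.
\end{proof}

\subsection{The drop grows with the number of late steps}

\begin{proposition}\label{drop}
There is $c_0>0$ such that every chain $\gamma$ with at least $k$ late steps satisfies
$\Delta(\gamma)\ge c_0k$.
\end{proposition}

\begin{proof}
{\sl Almost minimizing descendants end near $\ck'$.} Let $y\in K_{J+1}\setminus N_{J+3}$. Then
$y\in N_J\setminus K_{J+4}$, so $y$ has a singular time in $(J\tau,(J+4)\tau)$, and $Q_{J,J+4}$ takes a
negative value by Lemma \ref{hess}(b). The corresponding points $[y]_J$ form a compact set. Hence there
are $\varepsilon,c_1>0$ with this property:
\begin{itemize}
\item[$(**)$] a chain of $X_{J,b}$, with $b\ge J+4$, whose foot is such a $y$ and whose points
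$x_{J+1},\dots,x_{J+4}$ are within $\varepsilon$ of $q_{J+1}(y),\dots,q_{J+4}(y)$, has drop larger than
$c_1$.
\end{itemize}
Indeed, $S$ is uniformly strictly concave on a segment of definite length centered at this chain, in
the variables $x_J,\dots,x_{J+3}$. We follow a half of the segment on which the initial derivative is
non-positive.

We also take $\varepsilon<\min(\eta_0,\rho/8)$ so small that a step within $\varepsilon$ of
$(q_{b-1}(y),q_b(y))$, with $y\in K_{b-2}$, has its momentum $(x_b,p_b^-)$ near $\ck'$. Let $c$ be given
by Lemma \ref{deform} for $T=4$ and this $\varepsilon$.

Let $\gamma\in X_b(x)$ have finite drop, and let $\iota=S(\gamma)-\Delta(\gamma)$. Take a descendant
$\beta_0$ of $\gamma$ with $S(\beta_0)<\iota+\min(c,c_1)$. Apply Lemma \ref{deform} to the constant path
$\beta_0$. We obtain a chain $\beta_1$, an index $J$, a point $y$, and the descendant
$\beta=(\beta_1)^J$ of $\beta_0$. As $S(\beta)\ge\iota$, (a) and (b) hold. If $J\le b-4$, then $(**)$
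applies to $\beta$ and gives a descendant of $\gamma$ with action less than $\iota$, which is
impossible. So $J\ge b-3$, the point $y$ is in $K_{b-2}$, and the last step of $\beta$ is within
$\varepsilon$ of $(q_{b-1}(y),q_b(y))$.

We have proved that $\gamma$ has descendants $\beta$ whose action is arbitrarily close to $\iota$, whose
last step has length at most $\rho/2$, and whose last momentum $(x_b,p_b^-)$ is near $\ck'$.

\smallskip
{\sl Adding one step.} Let $\gamma x'$ be the chain obtained by appending $x_{b+1}=x'$ to $\gamma$. If
$\beta$ is a descendant of $\gamma$, then $\beta x'$ is a descendant of $\gamma x'$. Hence
$\Delta(\gamma x')\ge\Delta(\gamma)$.

Assume that the new step is late and that $\Delta(\gamma)$ is finite, and take $\beta$ as above. In the
chain $\beta x'$, the momentum $p_b^-$ is near $\ck'$ and $p_b^+$ is near $\cb$. Therefore
$|\partial S/\partial x_b|\ge d_0$. The two steps adjacent to $x_b$ have length at most $\rho/2$, and
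for such steps the $h_j$ have bounded second derivatives. Moving $x_b$ alone thus lowers the action
monotonically by a constant $c_0>0$. So $\Delta(\gamma x')\ge\Delta(\gamma)+c_0$, and the proposition
follows by induction on the number of steps.
\end{proof}

\section{Mountain pass and conclusion}\label{sec4}

\subsection{The orbits of $R$ lie in wells of infinite depth}

\begin{defi}
The \emph{depth} of $w\in R$ at time $b$ is
\[
D_b(w)=\inf_\Gamma\ \max_s\ S(\Gamma(s))-f_b(w),
\]
where $\Gamma$ ranges over the paths in $X_b(q_b(w))$ from $e_b(w)$ to a chain of action less than
$f_b(w)$. If there is no such path, the depth is $+\infty$.
\end{defi}

By Lemma \ref{well}, we always have $D_b(w)\ge a_0\eta_0^2$.

\begin{proposition}\label{depth}
For all $w\in R$ and $b\in\Z$, we have $D_b(w)=+\infty$.
\end{proposition}

\begin{proof}
Fix $D>0$. We will find $c>0$ such that
\begin{equation}\label{decrease}
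D_b(w)\le D\quad\Longrightarrow\quad D_{b+1}(w)\le D_b(w)-c/3 .
\end{equation}
Iterating this from a finite depth would give a negative one, so the proposition follows.

\smallskip
{\sl Choice of the constants.} Choose $T$ with $c_0(T-6)>D$. Choose $\varepsilon\in(0,\eta_0)$ so small
that, for all $y\in\Lambda$, $w\in R$ and $j\in\Z$:
\begin{itemize}
\item[(E1)] if $[y]_j\in\cb$, every step within $\varepsilon$ of $(q_j(y),q_{j+1}(y))$ is late;
\item[(E2)] if $(q_j(y),q_{j+1}(y))$ is within $\varepsilon$ of $(q_j(w),q_{j+1}(w))$, then
$y\in K_{j+4}$.
\end{itemize}
For (E2), note that $z_j(y)$ is then close to $z_j(w)$. As $\cy$ is embedded, $[y]_j$ is close to
$[w]_j$ in $\cy$. The latter point belongs to the compact set $\Phi^{-5\tau}(\ck)$, which lies in the
open set $\Phi^{-4\tau}(\cn)$. Let $c$ be given by Lemma \ref{deform}. We may assume that
$c<a_0\eta_0^2$.

\smallskip
{\sl Extension and deformation of a path.} Write $D_b=D_b(w)\le D$ and $F=f_{b+1}(w)$. Take a path that
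realizes $D_b$ up to less than $c/3$, and append $q_{b+1}(w)$ to all its chains. This gives a path
$\Gamma$ in $X_{b+1}(q_{b+1}(w))$, from $e_{b+1}(w)$ to a chain of action less than $F$, on which
\[
S<F+D_b+c/3 .
\]
Let $\Gamma_1$ be given by Lemma \ref{deform}. By the semicontinuity of $J^\pm$ and a partition of
unity, there is a continuous function $t(s)$ such that
$J^-(\Gamma_1(s))\le t(s)\le J^+(\Gamma_1(s))$. Then $\Gamma_2(s)=\Gamma_1(s)^{t(s)}$ is a path, and
each $\Gamma_2(s)$ is a descendant of $\Gamma(s)$.

The points $y\in N_{b+1}$ with $q_{b+1}(y)=q_{b+1}(w)$ are isolated, hence countable. So we can choose
\[
\ell\in(F+D_b-2c/3,\ F+D_b-c/3)
\]
different from $f_{b+1}(y)$ for all these points. Note that $\ell>F\ge S(\Gamma_2(0))$. If $S<\ell$ on
all of $\Gamma_2$, then \eqref{decrease} holds. Otherwise, let $s$ be the first parameter with
$S(\Gamma_2(s))=\ell$.

\smallskip
{\sl The chain $\Gamma_2(s)$ has a large drop.} Let $\gamma=\Gamma_1(s)$, and let $J$ and $y$ be as in
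Lemma \ref{deform}. We have $S(\gamma^J)\ge\ell>S(\Gamma(s))-c$. So (a) and (b) hold, with $b+1$ in
place of $b$.

Suppose that $J+T>b+1$. Then (a) applies to the last step of $\Gamma(s)$, which is
$(q_b(w),q_{b+1}(w))$. By (E2), $y\in K_{b+4}\subset K_{J+3}$, and (b) gives $J=b+1$. Hence $t(s)=b+1$
and $\Gamma_2(s)=e_{b+1}(y)$. This gives $\ell=f_{b+1}(y)$, contrary to the choice of $\ell$.

So $J+T\le b+1$, and $y\notin K_{J+3}$ by (b). Then $[y]_j\in\cb$ for $j\ge J+6$. By (a) and (E1), the
steps of $\gamma$ of index $J+6,\dots,J+T-1$ are late. By (S2) they are also steps of $\Gamma_2(s)$.
Proposition \ref{drop} now gives $\Delta(\Gamma_2(s))>D$, so $\Gamma_2(s)$ has a descendant of action
less than $\ell-D<F$.

We go down from $e_{b+1}(w)$ to $\Gamma_2(0)$, follow $\Gamma_2$ up to the parameter $s$, and go down to
this descendant. Along this path $S\le\ell$, which proves \eqref{decrease}.
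\end{proof}

\begin{proposition}\label{minimal}
Let $w\in R$, and let $\Omega_0$ be the connected component of $\Omega$ that contains $w$. Every chain
$\beta\in X_b(q_b(w))$ whose foot is in $\Omega_0$ satisfies $S(\beta)\ge f_b(w)$.
\end{proposition}

\begin{proof}
For $b'>b$, let $\beta'$ be $\beta$ followed by $q_{b+1}(w),\dots,q_{b'}(w)$. Then
$S(\beta')-f_{b'}(w)=S(\beta)-f_b(w)$. By Proposition \ref{depth}, it is enough to join $e_{b'}(w)$ to
$\beta'$ by a path in $X_{b'}(q_{b'}(w))$ for some $b'$.

Let $y(s)$ be a path in $\Omega_0$ from $w$ to the foot of $\beta$. Choose $a<b$ such that this path
lies in $N_a$ and $\beta\in X_{a,b}$. Let $g_0,g_1:[a,b]\to\tM$ be the broken geodesics through the
points of $e_b(w)$ and of $\beta$. As $\tM$ is simply connected, they are joined by a homotopy $g_s$
with $g_s(a)=q_a(y(s))$ and $g_s(b)=q_b(w)$. Extend each $g_s$ beyond $b$ by the broken geodesic through
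the $q_j(w)$, whose speed is at most $\rho/4$.

Choose an integer $k\ge2$ such that $d(g_s(t),g_s(t+1/k))<\rho$ for all $s$ and $t$. For large $b'$,
there is a homeomorphism $\psi$ of $[a,b']$ that is affine with slope $1/k$ on $[a,a+k(b-a)]$, and
affine with slope at most $2$ on the remaining interval. The points $x_j=g_s(\psi(j))$, $a\le j\le b'$,
with the foot $y(s)$, then define a path in $X_{a,b'}(q_{b'}(w))$.

It remains to join the two ends of this path to $e_{b'}(w)$ and $\beta'$. For $s=0,1$, we replace $\psi$
by $\psi_u=(1-u)\psi+u\,\mathrm{id}$, $u\in[0,1]$. Since $\psi\le\psi_u$, the slope of $\psi_u$ is at
most $1$ where $\psi_u<b$, and it is at most $2$ elsewhere. So $g_s\circ\psi_u$ has speed less than
$\rho$, and its values at the integers form a chain.
\end{proof}

\subsection{There is no singular point}\label{nosing}
Take $w\in R$ and its component $\Omega_0$. Since $\Lambda$ is connected and $\Omega\ne\Lambda$, there
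is a sequence $(y^n)$ in $\Omega_0$ that converges to a point $y^\infty\notin\Omega$.

The point $y^\infty$ belongs to none of the closed sets $K_j$. So, for every $k$, we have
$y^n\notin K_{-k}$ when $n$ is large, and then $[y^n]_j\in\cb$ for all $j\ge 3-k$. Thus the number of
late steps of $e_0(y^n)$ tends to infinity, while its action $f_0(y^n)$ stays bounded. By Proposition
\ref{drop}, the chains $e_0(y^n)$ have descendants $\beta_n$ with $S(\beta_n)\to-\infty$. The foot moves
continuously along a path of chains, so the foot of $\beta_n$ is in $\Omega_0$.

The points $q_0(y^n)$ are bounded, and $d(q_j(w),q_{j+1}(w))\le\rho/4$. Hence there is $b>0$,
independent of $n$, such that $q_0(y^n)$ can be joined to $q_b(w)$ by $b$ steps of length at most
$\rho/2$. Appending these steps to $\beta_n$ changes its action by a bounded amount. We obtain chains of
$X_b(q_b(w))$ with feet in $\Omega_0$ and arbitrarily negative action. This contradicts Proposition
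\ref{minimal}.

The standing hypotheses are therefore untenable: \emph{if $\mu_\cy=0$, then $\cy$ has no singular
point.}

\subsection{Proof of the Main Theorem}
We have just shown that (ii) implies the last assertion, and hence (i) and (iii).

Assume (iii). By \eqref{jump}, $\nu$ is bounded on a positive half-orbit of $\widehat\cy$. But
$\nu(\Phi^kz)=km_0+O(1)$ as $k\to+\infty$. So $m_0=0$, which is (ii).

Assume (i). On $\cl$ the map $W$ never has the eigenvalue $1$, so $\mu_\cl=0$, and $\nu$ is constant on
$\cl\times\{0\}$. The map $q_0:\Lambda\to\tM$ is a diffeomorphism. Fix $x_m\in\tM$. By Lemma
\ref{gen}.1, the function
\[
(x_0,\dots,x_{m-1})\mapsto f_0(q_0^{-1}(x_0))+\sum_{j=0}^{m-1}h_j(x_j,x_{j+1})
\]
has a minimum. By Lemma \ref{gen}.2, the minimizer is $(q_j(y))$ for some $y\in\Lambda$. By Lemma
\ref{hess}(b), $y$ has no singular time in $(0,1)$. The time $0$ is not singular either, so
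\eqref{jump} gives $m_0=0$, which is (ii). \qed

\subsection{Proof of the corollaries}

\noindent{\bf Proof of Corollary \ref{corauto}.} Here $\cy=\cl\times\T$, and $\mu_\cy$ is the pull-back
of $\mu_\cl$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cortorus}.} A graph satisfies (i), hence (ii). Conversely, if
$\mu_\cy=0$, then $\cl$ is a finite covering of $M$. In a finite or finitely generated nilpotent group,
every homomorphism from a subgroup of finite index to $\R$ extends to the whole group. So
$H^1(M;\R)\to H^1(\cl;\R)$ is onto, and Lemma \ref{graph} applies. \qed

\medskip
The last corollary uses the following result from \cite{Kr}.

\begin{kathm}
A smooth closed connected exact Lagrangian submanifold of the cotangent bundle of a closed manifold has
zero Maslov class.
\end{kathm}

This extends to $C^1$ submanifolds. Indeed, such a submanifold is locally the graph of the differential
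of a $C^2$ function in a Darboux chart. Mollifying these functions, one chart at a time, gives a
$C^1$-close smooth Lagrangian submanifold with the same Liouville and Maslov classes.

\medskip
\noindent{\bf Proof of Corollary \ref{corexact}.} If $\cl$ is homotopic to the zero section, then
$\pi_{|\cl}$ is a homotopy equivalence, so the hypothesis on the Liouville class holds.

A translation by a smooth closed $1$-form preserves the Tonelli property, so we may assume that $\cl$ is
exact. The manifold $\cy^e$ fibers over $\T$ with connected fiber $\cl$, and its Liouville class
vanishes on this fiber. So this class is a multiple of $[dt]$, and a translate of $\cy^e$ is exact.
Hence $\cy^e$ has zero Maslov class.

This Maslov class is $\mu_\cy$. Indeed, for $u\in[0,1]$ the planes
\[
\{(\xi+us\,X_H,\ s,\ -u\,d_xH\cdot\xi-us\,\partial_tH);\ \xi\in T_x\cl_t,\ s\in\R\}
\]
are Lagrangian, and they join $T\cl_t\oplus\R\partial_t$ to $T\cy^e$. We conclude with the Main Theorem
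and Lemma \ref{graph}. \qed

\subsection{Proof of Proposition \ref{examples}}

\noindent 1. Let $M$ be the flat Klein bottle, the quotient of $\R^2$ by
$(q_1,q_2)\mapsto(q_1+1,-q_2)$ and $(q_1,q_2)\mapsto(q_1,q_2+1)$. The set $\{p=\pm dq_2\}$ is a
connected Lagrangian submanifold. It is invariant under the geodesic flow and covers $M$ twice.

\medskip
\noindent 2. By \cite[Corollary 1.6]{EEMS}, there is a Lagrangian embedding of $S^1\times S^2$ in
$T^*\R^3$ with zero Maslov class. On a closed $3$-manifold, choose a mechanical Hamiltonian that
coincides in a chart with the isotropic harmonic oscillator of period $1$. Its time-one map is the
identity on a small ball of the phase space. A rescaled copy of $S^1\times S^2$ in this ball is
invariant, and it does not project onto $M$.

\medskip
\noindent 3. Give $S^3$ the round metric whose great circles have length $1$. Let
$\mathcal O$ be the complement of the zero section in $T^*S^3$, let $r=|p|$, and let $G^t$ be the
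Hamiltonian flow of $r$ on $\mathcal O$. This flow commutes with the dilations of the fibers, and
$G^1=\mathrm{id}$.

\smallskip
{\sl The submanifold.} The bundle $T^*S^3$ has a nowhere vanishing section. The pull-back of
$T\mathcal O$ by this section is $TS^3\otimes\mathbb C$, and $H^2(S^3;\R)=0$. By the Gromov--Lees
$h$-principle (see \cite{EM}), the section is therefore homotopic in $\mathcal O$ to a Lagrangian
immersion, whose double points we may assume to be transverse. In odd dimension, such points can be
removed by a local Lagrangian surgery that preserves orientability \cite{Po}.

We obtain a smooth closed connected oriented Lagrangian submanifold $\cl\subset\mathcal O$ that is
homologous to the zero section. It is not a graph, because every closed $1$-form on $S^3$ has a zero.
After a dilation, $r>3$ on $\cl$.

Call \emph{rays} the orbits of the Liouville vector field $Z=p\,\partial_p$ in $\mathcal O$. They are
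parametrized by the $5$-dimensional unit cotangent bundle $\Sigma$. The field $Z$ is tangent to $\cl$
exactly at the zeros of $\lambda_{|\cl}$. We perturb $\cl$ among the graphs of exact forms in a
Weinstein neighbourhood. By Thom's multijet transversality theorem, we can arrange that:
\begin{itemize}
\item no ray contains three points of $\cl$ (a condition of codimension $10$ on $\cl^3$);
\item the zeros of $\lambda_{|\cl}$ are non-degenerate;
\item the ray through such a zero contains no other point of $\cl$ (a condition of codimension $8$ on
$\cl^2$).
\end{itemize}

\smallskip
{\sl A function vanishing on $\cl$.} We claim that there are smooth functions $\alpha,\beta$ on $\Sigma$
such that $g=r^2+\alpha r+\beta$ vanishes on $\cl$. By a partition of unity on $\Sigma$, it is enough to
find them near each ray.

If the ray misses $\cl$, take $r^2$. If it meets $\cl$ at one or two points without tangency, then the
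nearby pieces of $\cl$ lie in hypersurfaces $r=r_i$, where the $r_i$ are functions on $\Sigma$. We take
$(r-r_1)^2$ or $(r-r_1)(r-r_2)$.

Finally, let the ray be tangent to $\cl$ at $x$. If a function $g_0$ vanishes on $\cl$, then $X_{g_0}$
is tangent to $\cl$, and $Zg_0=\lambda(X_{g_0})$. So $Zg_0(x)=0$, and $Z^2g_0(x)$ is the Hessian at $x$
of a local primitive of $\lambda_{|\cl}$, evaluated on $Z(x)$ and $X_{g_0}(x)$. This Hessian is
non-degenerate and $X_{g_0}(x)$ can be any vector of $T_x\cl$, so we can choose $g_0$ with
$Z^2g_0(x)\ne0$. By Malgrange's preparation theorem, near $x$ the function $g_0$ is the product of a
non-vanishing function and a monic quadratic polynomial in $r$. This proves the claim.

\smallskip
{\sl The Hamiltonian.} Choose $u$ such that $u(|p|)$ is smooth, has positive definite fiber Hessian for
$r<2$, and $u'=1$ for $r\ge2$. Choose a smooth function $\chi$ that vanishes near $0$ and equals $1$ for
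$r\ge1$. Set
\[
H=u(r)+\varepsilon\,\chi(r)\,g\circ G^{-t}.
\]
For small $\varepsilon>0$, the fiber Hessian of $H$ is positive definite on $\{r\le3/2\}$. On
$\{r\ge3/2\}$, homogeneity shows that there are constants $c,C>0$ such that its radial entry is at least
$2\varepsilon$, its tangential block is at least $(c-C\varepsilon)/r$, and its mixed entries are at most
$C\varepsilon/r^2$ in absolute value. So it is positive definite there too. The function $H$ grows
quadratically and $\partial_tH=O(1+r)$, so its flow is complete. Hence $H$ is Tonelli.

On $\{r>2\}$, the flow of $H$ is the composition of $G^t$ with the flow of $\varepsilon g$. The latter
preserves $\cl$, because $g$ vanishes on $\cl$. So $\cl_t=G^t(\cl)$, and $\cl_1=\cl$.

\smallskip
{\sl The autonomous example.} The submanifold $\cy^e\subset T^*(S^3\times\T)$ is diffeomorphic to
$\cl\times\T$. It projects with degree one and is not a graph. Let $E$ be the variable conjugate to $t$.
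Let $k$ be a smooth function, convex and superlinear in $(p,E)$, that vanishes near $\cy^e$. Then
$\exp(E+H)+k$ is an autonomous Tonelli Hamiltonian. It is constant on the Lagrangian submanifold
$\cy^e$, so its flow preserves $\cy^e$. \qed

\end{document}
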